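# ON REMOVABILITY OF THE BERS BOUNDARY

Claude

*Autonomous unpublished manuscript*

A compact set $K$ in the Riemann sphere is *holomorphically removable*, $K\in HR$, when Möbius transformations are the only homeomorphisms of the sphere that are holomorphic off $K$. A domain $\Omega$ is a *John domain* with center $z_0$ when, for some $\varepsilon>0$, each $z_1\in\Omega$ can be joined to $z_0$ by an arc in $\Omega$ along which
$$\operatorname{dist}(z,\partial\Omega)\ge\varepsilon \operatorname{dist}(z,z_1),$$
distances being chordal. Jones [10] proved that the boundary of a John domain is removable for continuous $W^{1,2}$ functions, and hence is $HR$. He was after the fractals of conformal dynamics, and by [5] his theorem covers the Julia sets of subhyperbolic polynomials. In this paper we carry that program from the dynamical plane to the parameter plane, on the Kleinian side of Sullivan's dictionary.

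Both questions asked in [10] now have answers. Ntalampekos [22], building on results announced by OpenAI [23], showed that the two kinds of removability coincide. Polynomial Julia sets can have positive area [4], and so need not be $HR$, although many more of them are known to be [11, 12]. Far less is known about the following question.

*Is the boundary of a space of stable conformal dynamical systems removable?*

Removable sets have zero area, so for the Mandelbrot set a positive answer would contain a well-known open problem. We do not solve that problem. We treat its counterpart for Kleinian groups, the boundary of Teichmüller space.

For a hyperbolic Riemann surface $X$ of finite type, Bers [1] realized Teichmüller space as a bounded domain $B_X$ of quadratic differentials on $X$. When $X$ is a once-punctured torus, this *Bers slice* is a plane domain. Pinching a curve on $X$ gives the *Maskit slice*, which consists of parameters $\mu$ for the groups $\langle z+2,\ \mu+1/z\rangle$; see [14]. Minsky [19] proved that these slices are Jordan domains. Miyachi [21] showed that their boundaries have a dense set of inward cusps, and Goodman [7] that they spiral infinitely at a dense set of points. To my knowledge, even the vanishing of their area was open. Our main result is

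**Theorem 1.** *Every Bers slice of the once-punctured torus is a John domain. So is the Maskit slice.*

Because of the cusps, the exterior of a slice is not a John domain. It therefore matters that Jones' theorem asks for the John condition on one side only. That theorem now gives

**Corollary 1.** *The boundary of each of these slices is removable for continuous $W^{1,2}$ functions, and is $HR$. A homeomorphism of the sphere which is $M$-quasiconformal off this boundary is $M$-quasiconformal everywhere.*

Standard properties of John domains ([17] and [24, Chapter 5]) give

**Corollary 2.** *The boundary of each of these slices has Hausdorff dimension strictly less than two. The Bers embedding is Hölder continuous on the closure of Teichmüller space.*

Thus a degenerate group in a Bers slice depends on its ending lamination $\xi\in\mathbb R$ in a Hölder continuous way. If $p/q$ is a convergent of $\xi$, the group lies within $Cq^{-a}$ of the $p/q$ cusp, for some $a>0$ depending only on the slice.

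In higher genus we can prove only the statement about measure, and only for almost every base surface.

**Theorem 2.** *For every genus $g\ge2$ and almost every closed Riemann surface $X$ of genus $g$, the boundary of $B_X\subset\mathbb C^{3g-3}$ has zero Lebesgue measure.*

The idea for Theorem 1 is that the modular group magnifies small pieces of a slice to unit size with bounded distortion. Hyperbolicity of this action at the fixed points of a pseudo-Anosov map is due to McMullen [18] and Kapovich [13]. We need it uniformly over all boundary groups, including those with arbitrarily short geodesics. It comes from a monotone quantity attached to the ideal triangulations of [9, 15], a relative of the positivity found by Neumann and Zagier [25]. The passage from "no bounded orbits" to uniform estimates follows an idea of Mañé [16].

Section 2 collects what we use from the literature. Sections 3–7 prove Theorem 1. Theorem 2 is independent of these sections and is proved in Section 8.

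## §2. Background Material

Let $S$ be a once-punctured torus. Its Teichmüller space is the upper half plane $\mathbb H$, and we put $\overline{\mathbb H}=\mathbb H\cup\hat{\mathbb R}$. Simple closed curves on $S$ are labelled by $\hat{\mathbb Q}$, the vertices of the Farey tessellation.

Consider representations of $\pi_1(S)$ in $PSL_2(\mathbb C)$ that are parabolic at the puncture. After lifting to $SL_2(\mathbb C)$, let $\tau_\alpha$ be the trace of the curve $\alpha$. For adjacent Farey triangles $(a,b,c)$ and $(b,a,c')$ we have (see [3])
$$\tau_a^2+\tau_b^2+\tau_c^2=\tau_a\tau_b\tau_c,\qquad \tau_c\tau_{c'}=\tau_a^2+\tau_b^2. \tag{2.1}$$
The nonzero solutions $(\tau_\infty,\tau_0,\tau_1)$ of the first equation, modulo changes of two signs, form a smooth complex surface $\mathcal R$. It parametrizes our representations up to conjugacy.

The group $\Gamma=PSL_2(\mathbb Z)$ acts holomorphically on $\mathcal R$, with $\tau_{g\alpha}^2(g\rho)=\tau_\alpha^2(\rho)$. We write $gv$ for the action on tangent vectors, and $T$ for the element $z\mapsto z+1$. Fix a complete Hermitian metric on $\mathcal R$.

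Let $\mathcal E$ be $\overline{\mathbb H}\times\overline{\mathbb H}$ with the diagonal of $\hat{\mathbb R}\times\hat{\mathbb R}$ removed. The next two results are Theorem B and the Pivot Theorem of Minsky [19].

**Lemma 2.1.** *Bers' simultaneous uniformization extends to a continuous, $\Gamma$-equivariant bijection $Q$ from $\mathcal E$ onto the set of discrete faithful points of $\mathcal R$. If $w$ or $z$ equals $\alpha\in\hat{\mathbb Q}$, then $\tau_\alpha^2=4$ at $Q(w,z)$.*

The map $Q(w,z)$ is antiholomorphic in $w\in\mathbb H$ and holomorphic in $z\in\mathbb H$. By continuity this holds also when the other variable is in $\hat{\mathbb R}$. No $\tau_\alpha$ vanishes on $Q(\mathcal E)$, since these groups have no elliptic elements.

**Lemma 2.2.** *There are $\varepsilon_0,c_0>0$ with the following property. If the curve $\infty$ has complex length $\lambda$ in $Q(w,z)$, with $\operatorname{Re}\lambda>0$ and $|\lambda|<\varepsilon_0$, then $2\pi i/\lambda$ is within hyperbolic distance $c_0$ of $z-\bar w+i$.*

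Near any point of $\mathcal R$ where $\tau_\infty^2=4$ we have holomorphic coordinates $(\lambda^2,m)$, defined by
$$\tau_\infty=2\cosh\frac\lambda2,\qquad \tau_k=2i\coth\frac\lambda2\,\sinh\frac{(m-k)\lambda}2,\quad k\in\mathbb Z. \tag{2.2}$$
When $\lambda=0$ this reads $\tau_k=2i(m-k)$.

We next describe the slices. For $w\in\mathbb H$, the projective structures with a cusp on the surface corresponding to $w$ form a complex line. Let $h_w:\mathbb C\to\mathcal R$ be the holonomy map on this line. The Bers embedding is a conformal map $\beta_w:\mathbb H\to B_w\subset\mathbb C$ satisfying
$$h_w(\beta_w(z))=Q(w,z). \tag{2.3}$$
It extends to a homeomorphism of the closures [19].

For the Maskit slice take $w=\infty$, and let $h_\infty(\mu)$ be the point $\lambda=0$, $m=\mu/2$. Then (2.3) defines a conformal map $\beta_\infty$ of $\mathbb H$ onto the Maskit slice $B_\infty$, continuous on $\mathbb H\cup\mathbb R$. The function $\beta_\infty(z)-2z$ is bounded and has period one, and $B_\infty$ contains the half plane $\operatorname{Im}\mu>2$. (See [14, 19].)

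The following is a case of Hejhal's holonomy theorem [26]. We include a short proof because $S$ has a puncture.

**Lemma 2.3.** *If $w\in\mathbb H$ and $z\in\hat{\mathbb R}$, the vectors $\partial Q/\partial\bar w$ and $h_w'(\beta_w(z))$ are linearly independent.*

*Proof.* As $w$ varies, the lines of projective structures form a holomorphic line bundle, the base having coordinate $\bar w$. Holonomy is a holomorphic, equivariant map on the total space. Let $Z$ be its critical set, and consider the sections $s_z:w\mapsto\beta_w(z)$. They are locally uniformly bounded, so they are holomorphic for all $z\in\overline{\mathbb H}$. It suffices to show that they miss $Z$.

For $z\in\mathbb H$ this is true, because holonomy is injective on the open set swept out by these sections. For $z\in\hat{\mathbb R}$, Hurwitz's theorem shows that $s_z$ either misses $Z$ or lies in $Z$. In the second case $s_{gz}\subset Z$ for all $g\in\Gamma$. Each fiber then meets $Z$ in an infinite bounded set, and so lies in $Z$. This is impossible. ∎

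From now on we fix one slice $B=B_{w_0}$ and write $h=h_{w_0}$, $\beta=\beta_{w_0}$. We also fix a family of unit speed geodesic rays $\gamma_\xi$, $\xi\in I$.

- For a Bers slice we may assume $w_0$ lies in the standard fundamental domain. Put $I=\hat{\mathbb R}$, and let $\gamma_\xi$ run from $w_0$ to $\xi$.
- For the Maskit slice put $I=[-\frac12,\frac12]$ and $\gamma_\xi(s)=\xi+ie^{-s}$.

Choose $Y>2$ so that all these rays start in the open box
$$\Pi=\{|\operatorname{Re}z|<1,\ Y^{-1}<\operatorname{Im}z<Y\}.$$
Points of $\Gamma\Pi$ will be called *thick*. The rest of $\mathbb H$ is the disjoint union of the translates of the horoball $\{\operatorname{Im}z\ge Y\}$. For a geodesic arc $\sigma$ let
$$G(\sigma)=\{g\in\Gamma: g\sigma\cap\Pi\ne\emptyset\}.$$
Let $\mathcal C$ be the set of $(w,z)\in\mathcal E$ for which the geodesic $[w,z]$ comes within distance one of $\overline\Pi$. This set is compact, and hence so is $Q(\mathcal C)$. We will often use the fact that
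$$gQ(w,z)\in Q(\mathcal C)\quad\text{whenever } \sigma\subset[w,z],\ g\in G(\sigma). \tag{2.4}$$

## §3. A Monotone Area

Let $v$ be a tangent vector at a point of $Q(\mathcal E)$, and put $u_\alpha=d\log\tau_\alpha(v)$. For a Farey triangle $\Delta=(a,b,c)$, listed counterclockwise, define
$$H_\Delta(v)=\operatorname{Im}\big[\overline{(u_b-u_a)}\,(u_c-u_a)\big].$$
This is twice the signed area of the Euclidean triangle with vertices $u_a,u_b,u_c$. Clearly $H_{g\Delta}(gv)=H_\Delta(v)$.

By (2.1), $\tau_a$ is a rational function of $\tau_b/\tau_a$ and $\tau_c/\tau_a$. These two ratios are therefore local coordinates on $\mathcal R$, and
$$u_a=u_b=u_c\quad\text{implies}\quad v=0. \tag{3.1}$$

Now cross the edge $(a,b)$ into the triangle $\Delta'=(b,a,c')$. Differentiating the second equation of (2.1) gives
$$u_c+u_{c'}-2u_a=2\theta\,(u_b-u_a),\qquad \theta=\frac{\tau_b^2}{\tau_a^2+\tau_b^2}\ne0,1. \tag{3.2}$$
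Since $H_{\Delta'}(v)=-\operatorname{Im}[\overline{(u_b-u_a)}(u_{c'}-u_a)]$, we obtain
$$H_\Delta(v)-H_{\Delta'}(v)=2\,(\operatorname{Im}\theta)\,|u_b-u_a|^2. \tag{3.3}$$
Formula (3.2) also shows that the nondegenerate form
$$\omega=d\log(\tau_b/\tau_a)\wedge d\log(\tau_c/\tau_a)$$
does not depend on $\Delta$. Hence $\omega$ is $\Gamma$-invariant.

By a *path* we mean a sequence $(\Delta_j)_{j\in\mathbb Z}$ of successively adjacent Farey triangles, without backtracking. It turns left or right in each triangle, and it has two ends $w,z\in\hat{\mathbb R}$ which depend continuously on the path. If it eventually turns about one vertex forever, that vertex is the corresponding end. Any two distinct points of $\hat{\mathbb R}$ are the ends of a path.

We consider only paths with $w\ne z$. We write $\theta_j$ for the value of $\theta$ at $Q(w,z)$ for the crossing from $\Delta_j$ to $\Delta_{j+1}$.

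**Lemma 3.1.** *If the sequence of turns is periodic, the numbers $\operatorname{Im}\theta_j$ are all positive or all negative. Moreover $\overline{Q(w,z)}=Q(z,w)$.*

*Proof.* The path is invariant under a hyperbolic element $g\in\Gamma$. The punctured torus bundle with monodromy $g$ has a layered ideal triangulation, with one tetrahedron for each edge crossed in a period. Lackenby [15] and Guéritaud [9], following Jørgensen, proved that in the complete hyperbolic structure all these tetrahedra are nondegenerate and positively oriented.

We recall their shapes. Let $A,B$ be generators representing the curves $a,b$, normalized so that $A^{-1}B^{-1}AB$ fixes $\infty$. The tetrahedron for the edge $(a,b)$ has vertices $\infty$, $A\infty$, $B\infty$ and $AB\infty=BA\infty$. The lower left entries of $A$ and $B$ are proportional, up to sign, to their traces. The cross ratio of the four vertices is therefore $-(\tau_b/\tau_a)^{\pm2}$. The exponent that gives the oriented shape is the same for every crossing, because $\Gamma$ acts transitively on crossings and preserves the orientation of $S$.

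So $\operatorname{Im}(\tau_b^2/\tau_a^2)$, and with it $\operatorname{Im}\theta$, has a constant strict sign along the path for the fiber group. The same is true for its complex conjugate. These are two distinct discrete faithful points of $\mathcal R$ fixed by $g$. By Lemma 2.1 they are $Q(w,z)$ and $Q(z,w)$, in some order. ∎

**Lemma 3.2.** *For any path and any tangent vector $v$ at $Q(w,z)$, the sequence $H_{\Delta_j}(v)$ is monotone. It is constant only if $v=0$.*

*Proof.* Approximate the path by periodic paths. By Lemmata 2.1 and 3.1, the numbers $\operatorname{Im}\theta_j$ are all $\ge0$ or all $\le0$, and $\overline{Q(w,z)}=Q(z,w)$. Monotonicity now follows from (3.3).

Suppose the sequence is constant and $v\neq0$. By (3.3), every edge $(a,b)$ crossed by the path is either *real*, meaning $\tau_b^2/\tau_a^2\in\mathbb R$, or *null*, meaning $u_a=u_b$.

Two consecutive edges cannot both be null, by (3.1). Nor can both be real. For then (2.1) would show that $\tau_a^2,\tau_b^2,\tau_c^2$ and $\tau_a\tau_b\tau_c$ are real on the triangle between them. This would give $Q(w,z)=\overline{Q(w,z)}=Q(z,w)$, contrary to injectivity. So real and null edges alternate, and no edge is of both kinds.

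Let $(a,b)$ be a real edge, with opposite vertices $c,c'$. The preceding edge is null and joins $c$ to $a$ or $b$, so $u_c\in\{u_a,u_b\}$. Likewise $u_{c'}\in\{u_a,u_b\}$. Since $u_a\ne u_b$ and $\theta\ne0,1$, formula (3.2) forces $\theta=\frac12$ and $u_c\ne u_{c'}$. Thus $\tau_a^2=\tau_b^2$, and the path makes opposite turns on the two sides of each real edge.

Suppose it made the same turn on both sides of some null edge. There would then be consecutive edges $(a,b),(c,b),(d,b)$, the first and last real, so that $\tau_a^2=\tau_b^2=\tau_d^2$. Then
$$\tau_b^2+\tau_c^2=\tau_a\tau_d=\pm\tau_b^2,$$
and the middle edge would be real too.

Hence the turns alternate throughout, and the path is periodic. By Lemma 3.1 it has no real edges, a contradiction. ∎

## §4. Long Twists

Let $(w,z)\in\mathcal E$ with $z\in\hat{\mathbb R}$. We define two subspaces $E_w$ and $E_z$ of the tangent space at $Q(w,z)$. Let $\xi$ be either $w$ or $z$.

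- If $\xi\in\hat{\mathbb Q}$, then $E_\xi=\ker d(\tau_\xi^2)$. By (2.2) this is a line.
- If $\xi$ is irrational, then $E_\xi$ consists of those $v$ for which $\sup_{g\in G(\sigma)}\|gv\|<\infty$. Here $\sigma\subset[w,z]$ is any ray ending at $\xi$.
- If $\xi=w\in\mathbb H$, then $E_w$ is the line spanned by $h_w'(\beta_w(z))$.

These definitions are $\Gamma$-equivariant. For both kinds of slice, $h'(\beta(z))$ spans $E_{w_0}$.

The next lemma explains why the first two definitions belong together. It is what allows us to deal with short geodesics.

**Lemma 4.1.** *Let $\sigma\subset[w,z]$ be a ray ending at $\xi\in\hat{\mathbb R}$. Let $\sigma_n$ be compact geodesic arcs whose initial points converge to that of $\sigma$, and whose terminal points are thick and converge to $\xi$. Suppose that vectors $v_n\in T\mathcal R$ converge to a vector $v$ at $Q(w,z)$, and that all the vectors $gv_n$, $g\in G(\sigma_n)$, lie in one compact subset of $T\mathcal R$. Then $v\in E_\xi$.*

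*Proof.* Since $\Pi$ is open, each $g\in G(\sigma)$ belongs to $G(\sigma_n)$ for large $n$. This settles the irrational case.

In the rational case we may assume $\xi=\infty$. For large $n$ the arc $\sigma_n$ rises into the horoball $\{\operatorname{Im}z\ge Y\}$. Its terminal point is thick, so it comes down again, at a point whose real part tends to $\pm\infty$. Hence $T^{-N_n}\in G(\sigma_n)$ for some integers with $|N_n|\to\infty$.

Let $\rho_n$ be the base point of $v_n$. Pass to a subsequence along which $T^{-N_n}\rho_n$ converges. Since $T$ preserves $\tau_\infty^2$, we can use (2.2) near both limit points. Call the coordinates $(\lambda^2,m)$ and $(\lambda^2,m')$. Near $\rho_n$ we regard $m'$ as a holomorphic function, by composing it with $T^{-N_n}$.

Where $\lambda\neq0$, formula (2.2) gives
$$\sinh\frac{(m-N_n-k)\lambda}2=\pm\sinh\frac{(m'-k)\lambda}2\qquad\text{for all }k,$$
with one choice of sign. So $(m-m'-N_n)\lambda\in2\pi i\mathbb Z$. The holomorphic function $\lambda^2(m-m'-N_n)^2$ is therefore constant near $\rho_n$. Differentiating it,
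$$d(\lambda^2)(v_n)=\frac{2\lambda^2\,\big(dm(v_n)-dm'(v_n)\big)}{N_n-m+m'}.$$
The numerator and $m,m'$ are bounded by hypothesis. Hence $d(\lambda^2)(v)=0$. ∎

## §5. Transversality

**Proposition 5.1.** *Let $(w,z)\in\mathcal E$ with $z\in\hat{\mathbb R}$. Then $E_w$ and $E_z$ have dimension at most one, and $E_w\cap E_z=\{0\}$.*

*Proof.* When $z$ is irrational, the geodesic $[w,z]$ contains thick points $o_n\to z$, for otherwise it would end in a single horoball. In that case we choose $g_n\in\Gamma$ with $g_no_n\in\Pi$.

**Step 1. The intersection when $w\in\hat{\mathbb R}$.** Take a path $(\Delta_j)$ from $w$ to $z$. We claim that $H_{\Delta_j}(v)\to0$ as $j\to+\infty$ whenever $v\in E_z$.

If $z$ is rational we may assume $z=\infty$. The triangles are eventually of the form $(\infty,k,k+1)$ with $|k|\to\infty$. Since $v$ is tangent to $\{\lambda=0\}$, we have $u_\infty=0$ and $u_k=dm(v)/(m-k)\to0$. The claim follows.

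If $z$ is irrational, then for large $n$ the point $o_n$ lies in a closed triangle $\Delta_{j_n}$, with $j_n\to\infty$. Only finitely many Farey triangles meet $\Pi$. Passing to a subsequence, we may assume that the paths $(g_n\Delta_{j_n+i})_{i\in\mathbb Z}$ converge to a path $(\Delta'_i)$, with ends $(w',z')\in\mathcal C$. We may also assume that $g_nv$ converges to a vector $v'$ at $Q(w',z')$. For each $i$,
$$H_{\Delta_i'}(v')=\lim_n H_{\Delta_{j_n+i}}(v).$$
By monotonicity the right side equals $\lim_{j\to\infty}H_{\Delta_j}(v)$, which does not depend on $i$. Lemma 3.2 gives $v'=0$, and the claim follows again.

The same reasoning applies at the end $w$. So for $v\in E_w\cap E_z$, the monotone sequence $H_{\Delta_j}(v)$ tends to zero at both ends. It is constant, and $v=0$ by Lemma 3.2.

**Step 2. The dimensions.** Only an irrational end needs proof, say $z$. Here $w\in\overline{\mathbb H}$ is arbitrary.

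Let $v\in E_z$. Along any subsequence for which $(g_nw,g_nz)\to(w',z')$ and $g_nv\to v'$, both $w'$ and $z'$ lie in $\hat{\mathbb R}$. Apply Lemma 4.1 to the arcs $g_n[o_n,o_1]$, and to the arcs $g_n[o_n,o_{n'}]$ with $n'$ much larger than $n$. It gives $v'\in E_{w'}\cap E_{z'}$, so $v'=0$ by Step 1.

Thus $g_nv\to0$. For $v_1,v_2\in E_z$ we get
$$\omega(v_1,v_2)=\omega(g_nv_1,g_nv_2)\to0,$$
because the base points stay in $Q(\mathcal C)$. Hence $\dim E_z\le1$.

**Step 3. The intersection when $w\in\mathbb H$.** We check that $\partial Q/\partial\bar w\in E_z$. If $z$ is rational, this holds because $\tau_z^2=4$ on $Q(\mathbb H,z)$.

If $z$ is irrational, let $D$ be the hyperbolic unit disk about $w$. For $g\in G([w,z])$, the antiholomorphic map $\zeta\mapsto gQ(\zeta,z)$ sends $D$ into the compact set $Q(\mathcal C)$. Cauchy's estimate, applied to the traces, bounds its derivative at $w$ independently of $g$.

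By Step 2 and Lemma 2.3, $E_z$ is the line spanned by $\partial Q/\partial\bar w$, and this line is not $E_w$. ∎

## §6. Some Inverse Branches

We now show that a small piece of the slice is a copy, with bounded distortion, of a piece of unit size. Suppose we are given $\xi_n\in I$, $s_n\ge0$ and $g_n\in\Gamma$ such that
$$g_n\gamma_{\xi_n}(s_n)\in\Pi,\qquad (g_nw_0,g_n\xi_n)\to(w,z). \tag{6.1}$$
Let $F$ be a holomorphic function near $Q(w,z)$ whose differential is injective on $E_w$. Such a function exists by Proposition 5.1. For $\zeta$ near $z$ put
$$q_n(\zeta)=F(Q(g_nw_0,\zeta)),\qquad q(\zeta)=F(Q(w,\zeta)).$$
By Lemma 2.1, $q_n\to q$ uniformly near $z$.

**Proposition 6.1.** *There are a neighborhood $V$ of $z$ in $\overline{\mathbb H}$ and numbers $a_n>0$ such that $q$ is injective on $V$ and, for all large $n$,*
$$C^{-1}a_n|q_n(\zeta)-q_n(\zeta')|\le|\beta(g_n^{-1}\zeta)-\beta(g_n^{-1}\zeta')|\le Ca_n|q_n(\zeta)-q_n(\zeta')|$$
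*whenever $\zeta,\zeta'\in V$. The constant $C$ is absolute.*

*Proof.* Write $\gamma_n=\gamma_{\xi_n}$, $b_n=\beta(\xi_n)$ and $G_n=G(\gamma_n[0,s_n])$. The set $G_n$ is finite and contains both $g_n$ and the identity. Define
$$U_n(\varepsilon)=\{t\in\mathbb C:\ |t-b_n|<\varepsilon,\ \operatorname{dist}(fh(t),fh(b_n))<\varepsilon\text{ for all }f\in G_n\},$$
$$M_n(t)=\max_{f\in G_n}\|fh'(t)\|,\qquad P_n=F\circ g_n\circ h.$$
For small $\varepsilon$ and large $n$, the function $P_n$ is defined on $U_n(\varepsilon)$. Since $h'\ne0$ on the compact set $\beta(I)$, we also have $M_n\ge\|h'\|\ge c$ there, for some $c\in(0,1]$.

**Step 1. A maximum principle.** We claim that for some $\varepsilon>0$ and all large $n$,
$$M_n(t)\le\varepsilon^{-1}|P_n'(t)|,\qquad t\in U_n(\varepsilon). \tag{6.2}$$
If not, then along a subsequence there are $\varepsilon_n\to0$ and $t_n\in U_n(\varepsilon_n)$ with $P_n'(t_n)/M_n(t_n)\to0$.

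Put $v_n=h'(t_n)/M_n(t_n)$. By (2.4), all the vectors $fv_n$, $f\in G_n$, lie in one compact subset of $T\mathcal R$. Choose $f_n\in G_n$ with $\|f_nv_n\|=1$, and $r_n\in[0,s_n]$ with $f_n\gamma_n(r_n)\in\Pi$. Passing to a subsequence, we may assume that $f_n\gamma_n(r_n)$ converges, that $(f_nw_0,f_n\xi_n)\to(w',z')$, and that $f_nv_n$ tends to a unit vector $v'$ at $Q(w',z')$. We may also assume that each of $r_n$ and $s_n-r_n$ is either bounded or tends to infinity.

We first show that $v'\in E_{w'}$. If $r_n\to\infty$, apply Lemma 4.1 to the arcs $f_n\gamma_n[0,r_n]$, traversed backwards. If $r_n$ is bounded, we may assume $f_n=f$ is constant and $\xi_n\to\xi$. Then $v'$ is a multiple of $fh'(\beta(\xi))$, which spans $E_{w'}$.

If $s_n-r_n\to\infty$, Lemma 4.1 applied to $f_n\gamma_n[r_n,s_n]$ gives $v'\in E_{z'}$ as well. This contradicts Proposition 5.1.

If $s_n-r_n$ is bounded, we may assume $g_nf_n^{-1}=k$ is constant. Then $g_nv_n\to kv'$, a nonzero vector in $E_w$. But
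$$dF(kv')=\lim P_n'(t_n)/M_n(t_n)=0,$$
contrary to the choice of $F$. This proves (6.2).

**Step 2. Inverting $P_n$.** Let $r=c\varepsilon^2/2$, and let $D_n$ be the disk of radius $r$ about $P_n(b_n)$. Lift a radius of $D_n$ through $P_n$, starting at $b_n$. As long as the lift stays in $U_n(\varepsilon)$, (6.2) shows that it has length less than $\varepsilon/2$, and so does its image under each $fh$, $f\in G_n$.

The lift therefore stays in the closure of $U_n(\varepsilon/2)$. This is a compact subset of $U_n(\varepsilon)$ on which $P_n'\ne0$. So every radius lifts completely, and we obtain a univalent map
$$\varphi_n:D_n\to U_n(\varepsilon),\qquad P_n\circ\varphi_n=\mathrm{id},\qquad\varphi_n(P_n(b_n))=b_n.$$

**Step 3. Conclusion.** Note that $q_n(g_n\xi_n)=P_n(b_n)$. Choose a connected neighborhood $V$ of $z$ so small that, for large $n$, $q_n(V)$ lies in the concentric disk $\frac12D_n$.

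By (2.3), both $\beta\circ g_n^{-1}$ and $\varphi_n\circ q_n$ are continuous lifts of $q_n|V$ through $P_n$. They agree at $g_n\xi_n$. The set where they agree is closed in $V$, and it is open because $P_n'\neq0$ on $U_n(\varepsilon)$. Hence
$$\beta\circ g_n^{-1}=\varphi_n\circ q_n\quad\text{on }V.$$
Koebe's distortion theorem gives the stated inequalities, with $a_n=|\varphi_n'(P_n(b_n))|$.

Finally, by (6.2) the map $g_nh\circ\varphi_n$ is $\varepsilon^{-1}$-Lipschitz. Letting $n\to\infty$, we get
$$\operatorname{dist}(Q(w,\zeta),Q(w,\zeta'))\le\varepsilon^{-1}|q(\zeta)-q(\zeta')|$$
on $V$. So $q$ is injective there. ∎

## §7. Proof of Theorem 1

Using Euclidean distances, put
$$R(\xi,s)=\frac{\operatorname{diam}\beta(\gamma_\xi[s,\infty))}{\operatorname{dist}(\beta(\gamma_\xi(s)),\partial B)},\qquad\xi\in I,\ s\ge0.$$
We will show that $R$ is bounded. By Koebe's theorem, if $D$ is a hyperbolic disk of radius $a$ and $\zeta\in D$, then
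$$\operatorname{diam}\beta(D)\le C(a)\operatorname{dist}(\beta(\zeta),\partial B), \tag{7.1}$$
and the distance on the right varies by at most a factor $C(a)$ over $D$. In particular $R(\xi,s)\le C(a)(1+R(\xi,s'))$ when $|s-s'|\le a$.

Suppose $R(\xi_n,s_n)\to\infty$, and write $\gamma_n=\gamma_{\xi_n}$. We may pass to a subsequence and change $s_n$ by bounded amounts. So we may assume that either $\gamma_n(s_n)$ is thick, or it lies in a horoball at depth tending to infinity.

**Case 1. The points $\gamma_n(s_n)$ are thick.** Choose $g_n$ and a subsequence so that (6.1) holds and $g_n\gamma_n(s_n)$ converges. Apply Proposition 6.1.

Fix $a$ so large that, for large $n$, $V$ contains the ray $g_n\gamma_n[s_n+a,\infty)$ and the hyperbolic unit disk about its initial point. The image of the ray under $q_n$ has bounded diameter. The disks converge to a disk, and $q$ is injective, so their images have diameter bounded below. By Proposition 6.1 and (7.1), $R(\xi_n,s_n+a)$ is bounded. This is a contradiction.

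**Case 2. The points $\gamma_n(s_n)$ lie deep in horoballs.** Let $\alpha_n\in\hat{\mathbb Q}$ be the base of the horoball. Then $\alpha_n\in I$. (For the Maskit slice, note that the horoball at $p/q$ has Euclidean radius $1/(2Yq^2)$.)

Choose $g_n$ with $g_n\alpha_n=\infty$, so that $w_n=g_nw_0$ satisfies $|\operatorname{Re}w_n|\le\frac12$. We have $\operatorname{Im}w_n<Y$, and the vertical ray $g_n\gamma_{\alpha_n}$ meets $\Pi$. After passing to a subsequence, (6.1) holds for the rays $\gamma_{\alpha_n}$, with $z=\infty$.

Take $F=\lambda^2$, as in (2.2). The kernel of $dF$ is $E_\infty$, so $dF$ is injective on $E_w$ by Proposition 5.1. Thus Proposition 6.1 applies.

Let $j(\zeta)=-1/\zeta$. For $\zeta\in V\cap\mathbb H$, let $\lambda$ be the complex length of the curve $\infty$ in $Q(w_n,\zeta)$, and put $p_n(\zeta)=i\lambda/2\pi$. Then $q_n=-4\pi^2p_n^2$. If $V$ is small and $n$ is large, Lemma 2.2 says that
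$$d_{\mathbb H}\big(p_n(\zeta),\,j(\zeta+e_n)\big)\le c_0,\qquad e_n=i-\bar w_n. \tag{7.2}$$
The numbers $e_n$ are bounded. Set
$$\zeta_n=g_n\gamma_n(s_n),\qquad o_n=j(\zeta_n),\qquad\eta_n=\operatorname{Im}o_n.$$
By assumption $\operatorname{Im}\zeta_n\to\infty$. Hence $o_n\to0$ and $|o_n|^2\le\eta_n\le|o_n|$.

*The rest of the ray.* Let $L_n=g_n\gamma_n[s_n,\infty)$. A geodesic through $o_n$ descends to $\mathbb R$ in at least one direction, along an arc of diameter at most $2\eta_n$. The point $j(w_n)$ lies behind $o_n$ on our geodesic and stays away from $0$. So for large $n$ the short arc is $j(L_n)$.

For $\zeta\in L_n$ we therefore have $|j(\zeta)-o_n|\le2\eta_n$ and $|j(\zeta)|\le3|o_n|$. In particular $L_n\subset V$. Also
$$|j(\zeta+e_n)-j(\zeta)|\le C|o_n|^2\le C\eta_n.$$
Together with (7.2) this gives $|p_n(\zeta)-o_n|\le C\eta_n$. Thus
$$\operatorname{diam}q_n(L_n)\le C\eta_n|o_n|. \tag{7.3}$$

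*A disk about $\zeta_n$.* Let $A_n$ be the closed hyperbolic disk of radius $2c_0+2$ about $\zeta_n$. It lies in $V$ for large $n$. On $A_n$, translation by $e_n$ moves points a hyperbolic distance that tends to zero.

Let $p=p_n(\zeta_n)$ and $p'=p_n(\zeta')$, where $\zeta'\in\partial A_n$. By (7.2), $d_{\mathbb H}(p,p')\ge1$, and both points lie in a hyperbolic disk of fixed radius about $o_n$. That disk is convex, so it contains $(p+p')/2$. Hence $|p-p'|\ge c\eta_n$ and $|p+p'|\ge c|o_n|$, and
$$\operatorname{diam}q_n(A_n)\ge c\eta_n|o_n|. \tag{7.4}$$

By (7.3), (7.4), Proposition 6.1 and (7.1), $R(\xi_n,s_n)$ is bounded. This contradiction shows that $R$ is a bounded function.

For a Bers slice, boundedness of $R$ is exactly the John condition, with center $\beta(w_0)$ and with images of geodesics as the arcs.

For the Maskit slice, periodicity gives the same estimate along all vertical lines below height one. Since $\beta(z)-2z$ is periodic and bounded, the estimate persists up to any fixed height. So each point of $B$ with $\operatorname{Im}\mu\le3$ is joined to the line $\operatorname{Im}\mu=3$ by a Euclidean John arc of bounded diameter. On a set of bounded diameter, the chordal metric is comparable to a constant multiple of the Euclidean metric, so these are chordal John arcs too. The half plane $\operatorname{Im}\mu>2$ is a round disk on the sphere and is contained in $B$. We complete the arcs, and treat the remaining points, by following radii of this disk to its center. Theorem 1 is proved. ∎

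## §8. Proof of Theorem 2

Let $\Sigma$ be a closed surface of genus $g\ge2$, with Teichmüller space $\mathcal T$ and mapping class group $\mathrm{Mod}$. The projective structures on $\Sigma$ form a vector bundle over $\mathcal T$, whose fiber over $X$ contains $B_X$. By Fubini's theorem it suffices to show that the Borel set $\bigcup_X\partial B_X$ is null in this bundle.

The structures whose holonomy contains a parabolic element lie in countably many proper analytic subsets, so we may discard them. Each remaining point of $\partial B_X$ has discrete, faithful and totally degenerate holonomy [1]. Its domain of discontinuity is connected, and the quotient is the marked surface $X$.

Let $\mathcal A$ be the set of $SL_2(\mathbb C)$ characters obtained by lifting these representations. Each $\rho\in\mathcal A$ determines its surface $X(\rho)$, equivariantly under $\mathrm{Mod}$. Holonomy is a local biholomorphism [26], so it is enough to prove that $\mathcal A$ is null among irreducible characters. We use the $\mathrm{Mod}$-invariant volume $\nu$ defined by Goldman's complex symplectic form. The argument is an unfolding over pants decompositions, in the manner of Mirzakhani [20].

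Let $L$ be Bers' constant, so that every hyperbolic metric on $\Sigma$ has a pants decomposition with all lengths at most $L$. For a pants decomposition $P$, let $\mathcal X_P$ be the set of characters that are irreducible on each pair of pants and for which each curve of $P$ is loxodromic, with translation length at most $L$.

**Lemma 8.1.** *There is a set $\mathcal D_P$ of finite volume which meets every orbit in $\mathcal X_P$ of the group generated by the Dehn twists about the curves of $P$.*

*Proof.* An irreducible character of a pair of pants is determined by its three boundary traces. So $\mathcal X_P$ is described by complex Fenchel–Nielsen coordinates $(\lambda_i,\vartheta_i)$. Here $0<\operatorname{Re}\lambda_i\le L$, and all imaginary parts may be taken in $[0,4\pi]$.

Translation in $\vartheta_i$ is the Hamiltonian flow of $\lambda_i$, up to a constant factor [6]. Hence $\nu$ is a constant multiple of Lebesgue measure in these coordinates. The $i$th Dehn twist adds $\lambda_i$ to $\vartheta_i$, so we may take $\mathcal D_P=\{0\le\operatorname{Re}\vartheta_i\le\operatorname{Re}\lambda_i\text{ for all }i\}$. ∎

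**Lemma 8.2.** *Each $\rho\in\mathcal A$ belongs to $\mathcal X_P$ for infinitely many $P$.*

*Proof.* The hyperbolic manifold of $\rho$ has no cusps and has a geometrically infinite end. By the theorem of Thurston and Bonahon [2], there are pleated surfaces in the homotopy class of $\Sigma$ which leave every compact set. Each has a pants decomposition $P_n$ with lengths at most $L$. Since $\rho$ is discrete and faithful, $\rho\in\mathcal X_{P_n}$.

The loops of length at most $L$ in a fixed loxodromic class stay in a compact set. So no decomposition occurs infinitely often among the $P_n$. ∎

Let $\mathcal D$ be the union of the sets $\mathcal D_P$ over representatives of the finitely many topological types of $P$. Then $\nu(\mathcal D)<\infty$. By the two lemmata, each $\rho\in\mathcal A$ satisfies $f\rho\in\mathcal D$ for infinitely many $f\in\mathrm{Mod}$.

For compact $U\subset\mathcal T$ let $\mathcal A_U=\{\rho\in\mathcal A:X(\rho)\in U\}$. The action of $\mathrm{Mod}$ on $\mathcal T$ is properly discontinuous, so the sets $f\mathcal A_U=\mathcal A_{fU}$ have bounded overlap. Therefore
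$$\sum_{f\in\mathrm{Mod}}\nu(\{\rho\in\mathcal A_U:f\rho\in\mathcal D\})=\sum_{f\in\mathrm{Mod}}\nu(\mathcal A_{fU}\cap\mathcal D)\le C(U)\,\nu(\mathcal D)<\infty.$$
The Borel–Cantelli lemma gives $\nu(\mathcal A_U)=0$. Since $U$ is arbitrary, Theorem 2 follows. ∎
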